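# The homotopy type of spaces of locally convex curves with prescribed monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A locally convex curve $\gamma:\mathbb R\to\mathbb S^2$ has monodromy $M\in SL_3(\mathbb R)$ if $\gamma(t+1)$ is a positive multiple of $M\gamma(t)$. N. C. Saldanha found the homotopy type of the space of these curves for $M=I$. We find it for every $M$. The proof goes through a general theorem: for every linear real semisimple group, every nilpotent element and every monodromy, the corresponding space of curves has the homotopy type of a space of holomorphic discs. This covers locally convex curves in $\mathbb S^n$ for all $n$. For elliptic monodromy the model reduces to an affine Springer fiber. As a corollary, for every split simple group, the closed curves with fixed initial frame have torsion-free homology concentrated in even degrees.

## 1. Introduction

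A smooth curve $\gamma:\mathbb R\to\mathbb S^2$ is *locally convex* when $\det(\gamma,\gamma',\gamma'')>0$ everywhere. Let $\mathcal L_M$ be the space of such curves with monodromy $M$, in the $C^\infty$ topology. Let $v$ be the positive multiple of $\gamma$ with $\det(v,v',v'')=1$. Lifting the frame $(v,v',v'')$ to the double cover $\widetilde{SL}_3\supset\mathbb S^3$ selects one of the two lifts $\pm\tilde M$ of $M$. Thus $\mathcal L_M=\mathcal L_{\tilde M}\sqcup\mathcal L_{-\tilde M}$.

Write $\approx$ for weak homotopy equivalence and set $W_d=\mathbb S^d\vee\mathbb S^{d+4}\vee\mathbb S^{d+8}\vee\cdots$. For closed curves, Little [L] counted the components and Saldanha [S] proved that
$$\mathcal L_{+\mathbf 1}\approx SO_3\times(\Omega\mathbb S^3\vee W_2),\qquad \mathcal L_{-\mathbf 1}\approx SO_3\times(\Omega\mathbb S^3\vee W_0).\tag{1}$$
The factor $SO_3$ is the initial frame, which is kept fixed in [S].

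Up to conjugation, every $\tilde M$ has the form $\exp(\pi\alpha\mathbf i)\exp(L)$. Here $\alpha\in[0,1]$, and $L\in\mathfrak{sl}_3$ has real eigenvalues and commutes with the rotation by $2\pi\alpha$ defined by the quaternion $\exp(\pi\alpha\mathbf i)$. For $\alpha=\frac12$, let $L'$ be the restriction of $L$ to the plane of rotation. For a pointed space $W$, put
$$\mathcal M(W)=(SO_3\times\Omega\mathbb S^3)\cup(SO_2\times W)\ \subset\ SO_3\times(\Omega\mathbb S^3\vee W).$$

**Theorem 1.** *For $M=I$ the equivalences (1) hold. For $M\ne I$ the homotopy type of $\mathcal L_{\tilde M}$ is as follows.*

| monodromy | $\mathcal L_{\tilde M}$ |
|---|---|
| $\alpha=0$ | $\mathcal M(\bigvee^pW_4)\sqcup\{p_1\text{ points}\}$ |
| $0<\alpha<\frac12$ | $\mathcal M(W_0\vee W_4)$ |
| $\alpha=\frac12$, $L'$ scalar | $\mathcal M(W_0\vee W_2)$ |
| $\alpha=\frac12$, $L'$ a Jordan block | $\mathcal M(W_0)$ for one lift of $M$, $\mathcal M(W_2)$ for the other |
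| $\alpha=\frac12$, $L'$ with two eigenvalues | $SO_3\times\Omega\mathbb S^3$ |
| $\frac12<\alpha<1$ | $\mathcal M(W_2\vee W_2)$ |
| $\alpha=1$ | $\mathcal M(\bigvee^pW_2)$ |

*Here $\bigvee^p$ is a wedge of $p$ copies, and $(p,p_1)$ depends on the Jordan form of $L$:*

| $L$ | $(p,p_1)$ |
|---|---|
| three distinct eigenvalues | $(4,4)$ |
| two distinct eigenvalues, not diagonalizable | $(3,2)$ |
| two distinct eigenvalues, diagonalizable | $(2,0)$ |
| nilpotent of rank $2$ | $(2,1)$ |
| nilpotent of rank $1$ | $(1,0)$ |

These spaces come from the equation $u'''+h_1u'+h_0u=0$ with periodic coefficients. The equations with monodromy conjugate to $M$ form the quotient of $\mathcal L_M$ by the centralizer of $M$. The components of these quotients are the symplectic leaves of the second Gel'fand–Dikii bracket [OK].

B. Shapiro and Khesin [SK] classified the components on $\mathbb S^2$ for every monodromy. The results on higher homotopy concern curves with fixed end frames. Besides [S], they include the CW model of Goulart and Saldanha for $\mathbb S^n$ [GS] and the computation for $\mathbb S^3$ by Alves, Goulart and Saldanha [AGS].

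We deduce Theorem 1 from a result which needs no restriction on the dimension or the group. Let $G\subset SL_N(\mathbb R)$ be a connected semisimple Lie group stable under transposition. Let $K=G\cap SO_N$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the splitting into skew and symmetric matrices. A *triple* consists of $e,h,f\in\mathfrak g$, possibly zero, with $e=f^T$, $h=[e,f]$ and $[h,e]=2e$. Every nilpotent element is conjugate to such an $f$ [CM]. Fix a triple and set
$$E=\tfrac14(e+f+ih),\quad H=i(e-f),\quad V=\mathfrak p_{\mathbb C}\cap\ker\operatorname{ad}\bar E,\quad S=f+\ker\operatorname{ad}e\subset\mathfrak g,\quad S'=E+V.$$
For $M\in G$ define
$$\mathcal L_M=\{\Gamma\in C^\infty(\mathbb R,G):\ \Gamma(x+1)=M\Gamma(x),\ \Gamma^{-1}\Gamma'\in S\}.$$
Suppose that $G=SL_{n+1}(\mathbb R)$ and that $f$ is the regular nilpotent supported on the subdiagonal, with positive entries there. Then $\Gamma\mapsto\Gamma e_1/|\Gamma e_1|$ identifies $\mathcal L_M$ with the space of locally convex curves in $\mathbb S^n$ with monodromy $M$ [DS].

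By the Jordan decomposition, after a conjugation we have
$$M=m\exp(s+f_\infty),$$
where $m\in K$ and $s\in\mathfrak p$ commute with each other and with a second triple $(e_\infty,h_\infty,f_\infty)$. Define $E_\infty,H_\infty$ as above and put $r=s/2+E_\infty$.

Let $\mathbb H=\{w=x+iy:\ y>0\}$ and $z=e^{2\pi iw}$. Let $\mathcal D_M$ be the space of pairs $(\varphi,k)$ with $\varphi:\mathbb H\to\mathfrak p_{\mathbb C}$ bounded and holomorphic, $k:\mathbb R\to K_{\mathbb C}$, and
$$\varphi(w+1)=m\varphi(w)m^{-1},\quad \varphi(i\infty)=r,\quad k(x+1)=mk(x),\quad k^{-1}\varphi k\in S'\ \text{ on }\mathbb R.$$
Both $k$ and $\varphi|_{\mathbb R}$ are taken in the Sobolev class $W^{1,2}$ on a period.

**Theorem 2.** *For every $G$, every $f$ and every $M$, we have $\mathcal L_M\approx\mathcal D_M$.*

For elliptic monodromy the model becomes algebraic. Let $\mathcal K^{\rm pol}$ be the set of maps $k$ as above which are finite sums $\sum k_\beta z^\beta$, $\beta\in\mathbb R$. Let $\mathcal K_+^{\rm pol}$ be the group of finite sums $g=1+\sum_{\beta>0}g_\beta z^\beta$ with values in $K_{\mathbb C}$ and $g(x+1)=mg(x)m^{-1}$.

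**Theorem 3.** *If $M=m\in K$, then*
$$\mathcal L_M\approx\mathcal K_+^{\rm pol}\backslash\{k\in\mathcal K^{\rm pol}:\ kEk^{-1}\text{ has only positive exponents}\},$$
*with the direct limit topology. For $M=I$, the subspace $\Gamma(0)=I$ is weakly equivalent to the generalized affine Springer fiber*
$$\{k\in K_{\mathbb C}[z]\backslash K_{\mathbb C}[z,z^{-1}]:\ kEk^{-1}\in z\,\mathfrak p_{\mathbb C}[z]\}.$$

**Corollary 1.1.** *Let $G$ be split and simple and let $f$ be regular. The integral homology of $\{\Gamma\in\mathcal L_I:\Gamma(0)=I\}$ is torsion-free and vanishes in odd degrees.*

The passage from $f$ to $E$ is the Kostant–Sekiguchi correspondence. Vergne [V] realized it using Kronheimer's work on Nahm's equations [Kr], and we follow the same plan with Hitchin's equations [H] on a half-cylinder. The use of a Dirichlet problem to study loop groups is due to Donaldson [D]. The relation between $M$ and $(m,r)$ is that of Simpson [Si] and, for real groups, of [BGM]. Our boundary condition is a Nahm pole, as in [GW] and [HM]. A different comparison of real and symmetric loop spaces appears in [CN].

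Section 2 introduces a space of flat connections and a space of Higgs pairs, and Section 3 retracts both onto their intersection. Sections 4 and 5 simplify them at the two ends of the cylinder, which proves Theorem 2. Section 6 proves Theorem 3 and Corollary 1.1.

For curves in $\mathbb S^2$, a point of $\mathcal D_M$ is a holomorphic family of binary quartics with a simple root marked along the boundary. Section 7 describes the *split* families, for which this root extends to the interior. Section 8 shows that the others form a space equivalent to a loop space. Section 9 attaches the missing cells and proves Theorem 1. This final strategy is the one of [S], with split families in the place of multiconvex curves.

## 2. Spaces of connections

A *family* is a continuous map from a compact polyhedron. Some of our auxiliary spaces are defined by estimates, or by conditions holding for small or large $y$. In those spaces a family must be continuous in $C^\infty_{\rm loc}$, with constants, exponents and neighborhoods independent of the parameter. Formally, we use the Kan complex of families parametrized by simplices. An inclusion $A\subset B$ is a weak equivalence if every family in $B$ can be deformed into $A$ while its subfamilies in $A$ remain in $A$.

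We have $[H,E]=2E$ and $\mathfrak p_{\mathbb C}=[E,\mathfrak k_{\mathbb C}]\oplus V$. The weights of $h$ on $\ker\operatorname{ad}e$ are nonnegative, and those of $H$ on $V$ are nonpositive. The map $(\xi,\sigma)\mapsto e^\xi\sigma e^{-\xi}$ from $[\bar E,\mathfrak p_{\mathbb C}]\times S'$ to $\mathfrak p_{\mathbb C}$ is locally biholomorphic at $(0,E)$. The same then holds at every $(0,\sigma)$, because $t^{-2}\operatorname{Ad}(t^H)$ contracts $S'$ to $E$ as $t\to\infty$. So there is a holomorphic map $\varpi$ from a neighborhood of $S'$ to $K_{\mathbb C}$ with
$$\varpi|_{S'}=1,\qquad \varpi(q)^{-1}q\,\varpi(q)\in S'.$$
This transversality also makes $\mathcal D=\mathcal D_M$ a Hilbert manifold.

Let $\omega=A+\Psi$ be a $\mathfrak g$-valued 1-form on $\mathbb H$, with $A$ in $\mathfrak k$ and $\Psi$ in $\mathfrak p$. We also write $\omega=(a,\varphi)$, where $a=\frac12(A_x+iA_y)$ and $\varphi=\frac12(\Psi_x-i\Psi_y)$. Maps $g$ with values in $G$, respectively $K_{\mathbb C}$, act by
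$$\omega\cdot g=g^{-1}\omega g+g^{-1}dg,\qquad \omega*g=(g^{-1}ag+g^{-1}\bar\partial g,\ g^{-1}\varphi g),$$
where $\bar\partial=\frac12(\partial_x+i\partial_y)$. The two actions agree when $g$ takes values in $K$.

The first action preserves *flat* forms. The second preserves *Higgs* forms, those with $\bar\partial\varphi+[a,\varphi]=0$. Put $\nabla=d+\operatorname{ad}A$ and
$$\mu_1=\nabla_x\Psi_x+\nabla_y\Psi_y,\qquad \mu_2=i\big(\partial_xA_y-\partial_yA_x+[A_x,A_y]+[\Psi_x,\Psi_y]\big).$$
Both conditions include $\nabla_x\Psi_y=\nabla_y\Psi_x$. A flat form is Higgs exactly when $\mu_1=0$, and a Higgs form is flat exactly when $\mu_2=0$. A direct computation gives two forms which are both flat and Higgs:
$$\omega_0=(f\,dx)\cdot y^{-h/2}=(0,E)*y^{H/2},\qquad \omega_\infty=((s+f_\infty)dx)\cdot y^{-h_\infty/2}=(0,r)*y^{H_\infty/2}.$$

A function or form $u$ is *twisted* if $u(w+1)=mu(w)m^{-1}$. Let $\mathfrak l$ be the algebra of complex matrices commuting with $m$ and $s$. Below, $\delta$ is a small positive number which may decrease from line to line.

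- A function is *small at $0$* if, for $y\le1$, it is $O(y^\delta)$ and all its iterated derivatives by $y\partial_x$ and $y\partial_y$ are bounded.
- It is *small at $\infty$* if, for $y\ge1$, it equals $u_0(y)+u_1(x,y)$, where $u_0=O(y^{-\delta})$ takes values in $\mathfrak l$ and has all $(y\partial_y)^ju_0$ bounded, and $u_1=O(e^{-\delta y})$ has all ordinary derivatives bounded.

By interpolation, the derivatives decay in the same way with a smaller $\delta$.

Let $\mathcal C$ be the space of pairs $(\kappa,\omega)$ such that:

- $\kappa:\mathbb R\to K$ is smooth and $\kappa(x+1)=m\kappa(x)$;
- $\omega$ is smooth and twisted;
- the coefficients of $y(\omega\cdot\kappa-\omega_0)$ are small at $0$, and those of $y(\omega-\omega_\infty)$ are small at $\infty$.

Let $\mathcal F,\mathcal H\subset\mathcal C$ be the subspaces where $\omega$ is flat, respectively Higgs.

## 3. Harmonic metrics

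**Proposition 3.1.** *The space $\mathcal F\cap\mathcal H$ is a deformation retract of both $\mathcal F$ and $\mathcal H$.*

We treat the two cases together, with the following notation.

| case | action | $\mu$ | $\mathfrak m$ | $B_1$ | $B_2$ |
|---|---|---|---|---|---|
| $\mathcal F$ | $\cdot$ | $\mu_1$ | $\mathfrak p$ | $\nabla_x-\operatorname{ad}\Psi_x$ | $\nabla_y-\operatorname{ad}\Psi_y$ |
| $\mathcal H$ | $*$ | $\mu_2$ | $i\mathfrak k$ | $\nabla_x-i\nabla_y$ | $\operatorname{ad}(\Psi_x+i\Psi_y)$ |

Let $u$ take values in $\exp\mathfrak m$. It is then positive Hermitian with determinant $1$, so $\operatorname{tr}u\ge N$, with equality only for $u=1$. For any form $\omega$, its transform by $u^{-1/2}$ has $\mu=0$ exactly when $-\sum_j B_j^\dagger(u^{-1}B_ju)=2\mu(\omega)$. Here $\dagger$ is the formal adjoint. After expansion this reads
$$\Delta_\omega u=\sum_j(B_ju)^*u^{-1}B_ju+\mu u+u\mu,\tag{2}$$
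where $\Delta_\omega=\nabla_x^2+\nabla_y^2-(\operatorname{ad}\Psi_x)^2-(\operatorname{ad}\Psi_y)^2$. Taking traces and using Cauchy–Schwarz, we get
$$\Delta\operatorname{tr}u=\sum_j|u^{-1/2}B_ju|^2+2\operatorname{tr}(\mu u),\qquad \Delta\log\operatorname{tr}u\ge-2|\mu|.\tag{3}$$
Separating Hermitian and skew-Hermitian parts gives $\sum_j|B_ju|^2=|\nabla u|^2+|[\Psi,u]|^2$. If $u$ and $v$ both solve (2), then $\operatorname{tr}(v^{-1}u)$ is subharmonic: transform by $v^{-1/2}$ and apply (3).

**Lemma 3.2.** *Let $u$ solve (2) on a disc, or on a half-disc with $u=1$ on the diameter. Bounds on $u$, $u^{-1}$ and all derivatives of $\omega$ imply bounds on all derivatives of $u$ on a smaller concentric (half-)disc. On a disc, the bound on $du$ persists for any positive Hermitian $u$ solving (2) up to a bounded error.*

**Proof:** Suppose that the bound on $du$ fails along a sequence. Rescale around a point which maximizes $|du|$ times the distance to the circular boundary. Equation (2) bounds $\Delta u$ in terms of $du$, so a subsequence converges in $C^1_{\rm loc}$. The limit is a bounded nonconstant solution for $\omega=0$, defined on a plane or on a half-plane with $u=1$ on its edge.

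Its trace is bounded and subharmonic, hence constant; on the half-plane we use $\operatorname{tr}u\ge N$. Then (3) gives $du=0$, a contradiction. Elliptic regularity bounds the higher derivatives. ∎

**Lemma 3.3.** *For $(\kappa,\omega)\in\mathcal C$, equation (2) has a unique bounded twisted solution $u:\mathbb H\to\exp\mathfrak m$ tending uniformly to $1$ as $y\to0$. It is continuous in families, and $u-1$ is small at $0$.*

**Proof:** First solve on $1/j\le y\le j$ with boundary value $1$, by the continuity method along $t\omega$, $0\le t\le1$. For openness, transform by the known solution. The linearization is then the operator $\Delta_\omega$ of the new form, which is invertible with Dirichlet conditions. Closedness follows from (3) and Lemma 3.2.

We have $|\mu|\le C\min(y^{\delta-2},y^{-\delta-2})$. By (3) and the maximum principle,
$$\log\frac{\operatorname{tr}u}N\le2C\int_0^\infty\min(y,t)\min(t^{\delta-2},t^{-\delta-2})\,dt.$$
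The right side is bounded and is $O(y^\delta)$. Letting $j\to\infty$, we obtain a bounded solution with $u-1=O(y^{\delta/2})$. Lemma 3.2 on rescaled discs of radius $y/2$ shows that $u-1$ is small at $0$.

For two solutions, $\operatorname{tr}(v^{-1}u)$ is bounded and subharmonic on $0<|z|<1$, with boundary value $N$. Hence $u=v$. Uniqueness and the uniform estimates give continuity in families. ∎

**Lemma 3.4.** *There is $c\in\exp\mathfrak m$, commuting with $m$, $s$ and the second triple, such that $u-c$ is small at $\infty$. This is uniform in families.*

**Proof:** All limits below allow the parameter to vary, which gives uniformity. Let $u_0(y)$ be the average over a period of the orthogonal projection of $u$ onto $\mathfrak l$, and let $u_1=u-u_0$.

*Decay of $u_1$.* A limit of translates of $u$ towards $i\infty$ is a bounded solution on the plane for the form $s\,dx$. By (3) it is a constant in $\mathfrak l$. Thus $u_1$, $du$ and $B_ju$ tend to $0$.

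Let $\omega^0$ be $\omega$ without its exponentially small part. Both sides of (2), evaluated at $(\omega^0,u_0)$, lie in $\mathfrak l$ and do not depend on $x$. Subtract these from (2), remove the averaged projection, and take $L^2$ norms over a period:
$$\|(\Delta-(\operatorname{ad}s)^2)u_1\|\le o(1)\big(\|u_1\|+\|du_1\|\big)+Ce^{-\delta y}.$$
Fourier expansion gives $\|\partial_xu_1\|^2+\|[s,u_1]\|^2\ge\varepsilon\|u_1\|^2$. So the bounded function $q=\|u_1\|^2$ satisfies $q''\ge\varepsilon q-Ce^{-\delta y}$ for large $y$, and therefore decays exponentially. By interpolation, so do $u_1$ and its derivatives.

*Convergence of $u_0$.* Now $u_0$ solves (2) for $\omega^0$ up to an exponentially small error. Since $s$ is central in $\mathfrak l$, it can be dropped from this equation. Let a dot denote $d/dt$, where $t=\log y$. Lemma 3.2 bounds $\dot u_0$, and the equation becomes
$$\ddot u_0-\dot u_0-Qu_0=O\big(|\dot u_0|^2+|Qu_0|^2+e^{-\delta t}\big).\tag{4}$$
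Here $Q\ge0$ is the Casimir operator of the second triple, whose kernel is the centralizer of that triple.

We claim that $\zeta=(\dot u_0,Qu_0)$ tends to $0$. A limit of translates in $t$ is a bounded solution $v(y)$ of (2) for $\omega_\infty$, defined for all $y>0$. Its trace is convex and bounded, so $\int_0^\infty y(\operatorname{tr}v)''dy<\infty$. By (3), $\int(|\dot v|^2+\langle Qv,v\rangle)dt<\infty$. Along some sequence $y_j\to0$, therefore, $v$ tends to an element $c'\in\ker Q$, which is itself a solution. The function $\operatorname{tr}(c'^{-1}v)\ge N$ is convex and bounded, hence nonincreasing, and it tends to $N$ along $y_j$. So $v=c'$, which proves the claim.

By (4), $\dot\zeta=\Lambda\zeta+O(|\zeta|^2+e^{-\delta t})$ for a constant matrix $\Lambda$. Its eigenvalues are $1$ and the roots of $\lambda^2-\lambda=\lambda_Q$, for $\lambda_Q$ a positive eigenvalue of $Q$. All are real and nonzero, so a solution tending to $0$ decays exponentially in $t$. Hence $u_0=c+O(y^{-\delta})$ with $c\in\mathfrak l\cap\ker Q$. The equation bounds the higher derivatives. ∎

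**Proof of Proposition 3.1:** Transform $\omega$ by $u^{-t/2}$, $0\le t\le1$. The constant $c^{-t/2}$ fixes $\omega_\infty$, so by Lemmas 3.3 and 3.4 this homotopy stays in $\mathcal F$, respectively $\mathcal H$. It ends in $\mathcal F\cap\mathcal H$. On that subspace $u=1$, by uniqueness. ∎

## 4. Conical connections

A pair in $\mathcal F$ is *conical* if $\omega\cdot\kappa=(\sigma(x)dx)\cdot y^{-h/2}$ for small $y$, where $\sigma$ takes values in $S$. A pair in $\mathcal H$ is *conical* if $\omega\cdot\kappa=(0,\sigma)*y^{H/2}$ for small $y$, where $\sigma$ is holomorphic on a strip around $\mathbb R$ and takes values in $S'$.

**Lemma 4.1.** *There is an analytic map $\eta\mapsto\xi$ from a neighborhood of $0$ in $C_b(\mathbb R,\mathfrak g)$ to $C_b^1(\mathbb R,\mathfrak g)$ such that $e^{-\xi}(f+\eta)e^\xi+e^{-\xi}(e^\xi)'$ takes values in $S$. It commutes with translations, and $\xi=0$ if $f+\eta$ already takes values in $S$.*

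**Proof:** The linearization in $\xi$ is $\xi'+[f,\xi]$, taken modulo $\ker\operatorname{ad}e$. The spaces $(\operatorname{ad}f)^j\ker\operatorname{ad}e$ span $\mathfrak g$, which is Kalman's controllability condition. So there is a smooth path $T:[0,1]\to\operatorname{End}\mathfrak g$ from the identity to $0$ such that $T'+(\operatorname{ad}f)T$ has image in $\ker\operatorname{ad}e$. Convolution with $T$ is a bounded right inverse of the linearization. Apply the implicit function theorem with $\xi=T*\zeta$, where $\zeta$ takes values in $(\ker\operatorname{ad}e)^\perp$. ∎

Because the map commutes with translations, bounds on the derivatives of $\eta$ give bounds on those of $\xi$.

**Lemma 4.2.** *In both $\mathcal F$ and $\mathcal H$, the inclusion of the conical pairs is a weak equivalence.*

**Proof:** We keep $\kappa$ fixed and deform $\theta=\omega\cdot\kappa$, with a small parameter $\tau\in[0,\tau_0]$. Estimates on strips of height comparable to $\tau$ refer to the coordinate $w/\tau$ and include all derivatives.

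*The flat case.* On the line $y=\tau$ we have $\tau\theta_x=f+O(\tau^\delta)$. Lemma 4.1 transforms this into $f+\eta\in S$, with $\eta=O(\tau^\delta)$. This is the restriction of a unique conical flat form, namely
$$\theta^\tau=\omega_0+\tau^{-1}\operatorname{Ad}\big((y/\tau)^{h/2}\big)\eta\,dx.$$
For $y\le2\tau$ we have $y(\theta^\tau-\omega_0)=O(y\tau^{\delta-1})=O(y^\delta)$, uniformly in $\tau$.

Both $\theta$ and $\theta^\tau$ are flat. Vertical parallel transport therefore extends the transformation to a map $g=1+O(\tau^\delta)$ on $\tau\le y\le2\tau$ with $\theta\cdot g=\theta^\tau$. Cut off $\log g$ near $y=2\tau$. Replace $\theta$ by $\theta\cdot g$ on this strip and by $\theta^\tau$ below it. The result is flat and conical, and it tends to $\theta$ as $\tau\to0$. If $\theta$ was conical for $y\le2\tau$, nothing has changed.

*The Higgs case.* On $\tau/2\le y\le4\tau$, in the rescaled coordinate, we have $\theta*(\tau/y)^{H/2}=(b,\psi)=(0,E)+O(\tau^\delta)$. A transformation $e^\xi$ makes $b$ vanish exactly when
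$$\bar\partial\xi=-J(\xi)b,\qquad J(\xi)=\frac{\operatorname{ad}\xi}{e^{\operatorname{ad}\xi}-1}.\tag{5}$$
The fundamental solution $e^{-w^2}/(\pi w)$ of $\bar\partial$ is integrable on horizontal strips. After cutting off $b$ near the edges of the strip, we can thus solve (5) by contraction, with $\xi=O(\tau^\delta)$ periodic. The new $\psi$ is holomorphic and close to $E$, and $\varpi(\psi)$ moves it into $S'$.

After another cutoff we have a map $g=1+O(\tau^\delta)$, equal to $1$ outside the strip, such that
$$\theta*g=(0,\sigma)*y^{H/2}\qquad\text{for }3\tau/4\le y\le2\tau,$$
with $\sigma$ holomorphic and in $S'$. If $\theta$ was conical for $y\le4\tau$, then $g=1$. Replace $\theta$ by
$$(\theta*g)(w+i\tau)*\Big(\frac y{y+\tau}\Big)^{\chi(y)H/2},$$
where $\chi=1$ for $y\le1$ and $\chi=0$ for $y\ge2$.

For $y\le\tau$ this form is conical, and $y$ times its difference from $\omega_0$ is again $O(y\tau^{\delta-1})$. For $\tau\le y\le1$ the last factor is bounded, with its $y\partial_y$-derivatives, and it carries $\omega_0(w+i\tau)$ to $\omega_0$. Translation preserves the condition at $\infty$. So the estimates are uniform in $\tau$.

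In both cases, conical families stay conical on a fixed strip. ∎

## 5. The cusp and the proof of Theorem 2

A pair in $\mathcal F$ is *normalized* if $\omega=\omega_\infty$ for large $y$. A pair in $\mathcal H$ is *normalized* if $\omega=(0,\hat\varphi)*y^{H_\infty/2}$ for large $y$, with $\hat\varphi(i\infty)=r$. Let $\mathcal F^c$ and $\mathcal H^c$ consist of the pairs which are both conical and normalized.

**Lemma 5.1.** *The inclusions $\mathcal F^c\subset\mathcal F$ and $\mathcal H^c\subset\mathcal H$ are weak equivalences.*

**Proof:** By Lemma 4.2 it suffices to normalize a family by a deformation supported at large $y$. We construct a twisted normalizing transformation $g$, with $g-1$ small at $\infty$, in three steps.

First, we make $\omega_y$, respectively $a$, agree with the model up to an exponentially small term. We use $e^{\xi(y)}$ with $\xi$ in $\mathfrak l\cap\mathfrak g$, respectively $\mathfrak l\cap\mathfrak k_{\mathbb C}$. For $t=\log y$ the equation is
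$$\dot\xi+[P,\xi]=-J(\xi)\eta,$$
where $P=-h_\infty/2$ or $H_\infty/2$, and $\eta=O(e^{-\delta t})$ is the given error. The eigenvalues of $\operatorname{ad}P$ lie in $\frac12\mathbb Z$. For $\delta<\frac12$, the linear part thus has a bounded right inverse on functions which are $O(e^{-\delta t})$. Contraction solves the equation for large $t$.

Second, transform by $y^{h_\infty/2}$, respectively $y^{-H_\infty/2}$. Then $\omega_y$, respectively $a$, is exponentially small, and an exponentially small $\xi$ removes it. In the flat case we integrate from $y=\infty$. In the Higgs case we solve (5) by contraction. On the eigenspace of $\operatorname{Ad}m$ with eigenvalue $e^{2\pi i\beta}$, $0<\beta\le1$, a fundamental solution is a multiple of $z^\beta/(1-z)$. It is integrable on the cylinder against $e^{\delta y}$ for small $\delta$.

Third, the flat form is now $B\,dx$ with $B$ independent of $y$. The estimates force $B$ to be constant, with $B-s-f_\infty\in\mathfrak l\cap\mathfrak g$ of $h_\infty$-weights at most $-3$. Similarly, the Higgs field is now holomorphic of polynomial growth in $y$, so it has a limit. This limit differs from $r$ by an element of $\mathfrak l\cap\mathfrak p_{\mathbb C}$ of $H_\infty$-weights at least $3$.

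The operators $\operatorname{ad}f_\infty$ and $\operatorname{ad}E_\infty$ map onto these weight spaces. So we can remove the difference, one weight at a time, by a constant $e^\xi$ with $\xi\in\mathfrak l$ of negative, respectively positive, weights. When we undo the power of $y$, this constant becomes $1+O(y^{-1/2})$. This completes the construction of $g$.

The deformation is given by $\exp(t\chi\log g)$, $0\le t\le1$, where the cutoff $\chi$ equals $1$ near $\infty$. Suppose that $\omega$ was already normalized. In the flat case $g$ is then parallel near $\infty$, and so is $\log g$. In the Higgs case $\operatorname{Ad}(y^{H_\infty/2})g$ is holomorphic, with a limit commuting with $r$, and the same holds for its logarithm. So normalized families remain normalized. ∎

**Proof of Theorem 2:** By Proposition 3.1 and Lemma 5.1, $\mathcal F^c\approx\mathcal H^c$. It remains to identify these two spaces.

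*The space $\mathcal F^c$.* Let $F:\mathbb H\to G$ solve $F^{-1}dF=\omega$, with $F=\exp(x(s+f_\infty))y^{-h_\infty/2}$ for large $y$. Then $F(w+1)=MF(w)m^{-1}$. For small $y$ we have $F\kappa=\Gamma(x)y^{-h/2}$ with $\Gamma\in\mathcal L_M$. A point of $\mathcal F^c$ is therefore a curve $\Gamma$ together with a pair $(\kappa,F)$ having this equivariance and this behavior at the two ends.

Given a family of curves, any choice of $(\kappa,F)$ over a subpolyhedron extends. First extend the equivariant map $FK:\mathbb H\to G/K$, which is prescribed near both ends and has contractible target. Then lift it to $G$ by the covering homotopy theorem, starting from large $y$. Near $y=0$ the lift is $\Gamma y^{-h/2}\kappa^{-1}$ with $\kappa(x,y)\in K$, and we make $\kappa$ independent of $y$ below some height. Hence $\mathcal F^c\approx\mathcal L_M$.

*The space $\mathcal H^c$.* Let $\mathcal D^{\rm an}\subset\mathcal D$ consist of the pairs which extend holomorphically to a strip around $\mathbb R$. This inclusion is a weak equivalence. Indeed, write $m=e^{2\pi i\Theta}$ with $\Theta\in i\mathfrak k$. Replace $\varphi$ by $\varphi(w+it)$, and convolve $z^{-\Theta}k$ with the Poisson kernel. Then retract holomorphically to $K_{\mathbb C}$ and correct by $\varpi$.

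Let $\mathcal E$ be the space of quadruples $(\varphi,k,\kappa,\Phi)$ where $(\varphi,k)\in\mathcal D^{\rm an}$, $\kappa$ is as before, and $\Phi:\mathbb H\to K_{\mathbb C}$ is smooth and twisted. We require that $\Phi\kappa=k(w)y^{H/2}$ for small $y$, and that $\Phi y^{-H_\infty/2}$ be holomorphic for large $y$, with limit $1$. The choice of this last germ is contractible. The preceding extension argument, with $K_{\mathbb C}/K$ in place of $G/K$, gives $\mathcal E\approx\mathcal D^{\rm an}$.

Map $\mathcal E$ to $\mathcal H^c$ by $\omega=(0,\varphi)*\Phi$. To construct lifts, note that a point of $\mathcal H^c$ defines a holomorphic $K_{\mathbb C}$-bundle on $0<|z|<1$, with holomorphic frames near both ends. After untwisting by $z^\Theta$, these frames extend the bundle to a neighborhood of the closed disc. A global holomorphic frame which agrees with the given one to high order at $0$ provides a lift to $\mathcal E$.

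By the Oka–Grauert principle [F], a continuous family of holomorphic bundles on a disc, parametrized by a simplex, has a continuous family of holomorphic frames. We adjust their jets at $0$ by a constant times the exponential of a polynomial. Two lifts differ by a twisted holomorphic map $g$ with $g(i\infty)=1$. The group of such maps is contracted by $g(w)\mapsto g(w+it)$, $0\le t\le\infty$. Hence $\mathcal E\approx\mathcal H^c$. ∎

We record two features of this proof. First, $F$ and $\Phi$ lift to covering groups. So if $\tilde M=\tilde m\exp(s+f_\infty)$, the curves with lifted monodromy $\tilde M$ correspond to the pairs with $\tilde k(x+1)=\tilde m\tilde k(x)$. Second, for $M=I$ the comparison consists of inclusions and projections which commute with the free action of $K$. Thus
$$\{\Gamma\in\mathcal L_I:\Gamma(0)=I\}\approx K_{\mathbb C}\backslash\mathcal D_I.\tag{6}$$

## 6. Polynomial loops

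Let $\mathcal K$ be the manifold of all $W^{1,2}$ maps $k:\mathbb R\to K_{\mathbb C}$ with $k(x+1)=mk(x)$. Twisted functions on $\mathbb R$ have Fourier series in real powers of $z$. Let $\Pi_\nu$ be the projection onto exponents greater than $\nu$.

Let $\mathcal P_+$ be the space of twisted $W^{1,2}$ functions with values in $\mathfrak p_{\mathbb C}$ and only positive exponents. Let $\mathcal K_+$ be the contractible group of twisted $W^{1,2}$ maps $g:\mathbb R\to K_{\mathbb C}$ such that $g-1$ has only positive exponents. In terms of the loop $\sigma=k^{-1}\varphi k$ in $S'$,
$$\mathcal D=\{(k,\sigma):\ k\sigma k^{-1}\in r+\mathcal P_+\}.$$
The group $\mathcal K_+$ acts on $k$ from the left. Its quotient maps are principal bundles [PS, Ch. 8], so dividing by it does not change homotopy types. We say that a point has *degree at most $\nu$* if $\Pi_\nu\sigma=0$.

**Lemma 6.1.** *For large $\nu$, a family in $\mathcal D$ can be deformed to one of degree at most $\nu$. The homotopy can be made arbitrarily small, and it fixes the members which already have such degree. Instead of $0$, one may prescribe any sufficiently small value of $\Pi_\nu\sigma$.*

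**Proof:** For a small $V$-valued loop $v=\Pi_\nu v$, put
$$\theta=\Pi_0(kvk^{-1}),\qquad q=k^{-1}(\varphi+\theta)k,\qquad T(v)=\Pi_\nu\big(\varpi(q)^{-1}q\,\varpi(q)\big).$$
The pair $(\varphi+\theta,k\varpi(q))$ lies in $\mathcal D$, and $T(v)$ is its value of $\Pi_\nu\sigma$.

Approximating $k$ by finite Fourier sums shows that the norm of the operator $v\mapsto\theta-kvk^{-1}$ tends to $0$ as $\nu\to\infty$. Since $\varpi=1$ on $S'$, it follows that $DT(0)-\mathrm{Id}\to0$. Also $T(0)\to0$, and $D^2T$ is bounded on a fixed ball. These statements are uniform in the family. The inverse function theorem now solves $T(v)=(1-t)T(0)+tv_1$ for any sufficiently small prescribed value $v_1$. ∎

**Lemma 6.2.** *Given an integer $j$, we can write $k=k_+k_1k_2$ locally and continuously on $\mathcal K$, where:*

- *$k_+\in\mathcal K_+$;*
- *$k_1\in\mathcal K^{\rm pol}$ has exponents in a fixed finite set;*
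- *$k_2$ is the product of two loops holomorphic on $1<|z|\le\infty$, one central with value $1$ at $\infty$ and the other equal to $1+O(z^{-j})$.*

**Proof:** Birkhoff's theorem [PS, Ch. 8] gives, locally and continuously, $z^{-\Theta}k=b_+b_-z^\lambda$. Here $\lambda$ is a fixed cocharacter, and $b_+$ and $b_-$ are holomorphic inside and outside the unit circle.

Choose a basis $n_1,\dots,n_d$ of $[\mathfrak k_{\mathbb C},\mathfrak k_{\mathbb C}]$ consisting of nilpotent elements. The map $(t_i)\mapsto\prod\exp(t_in_i)$ is polynomial and is a local chart of the derived group. Truncate Taylor series in this chart, at $0$ for $b_+$ and at $\infty$ for $b_-$. This gives $b_+=b_+'p_+$ and $b_-=p_-b_-'$, with $p_\pm$ polynomial in $z^{\pm1}$. Each $b'_\pm$ is a central factor with value $1$ at the base point, times a factor equal to $1$ to as high an order as we wish. Take $k_+=z^\Theta b_+'z^{-\Theta}$, $k_1=z^\Theta p_+p_-z^\lambda$ and $k_2=z^{-\lambda}b_-'z^\lambda$. ∎

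In particular, each class in $\mathcal K_+\backslash\mathcal K$ has a representative which is holomorphic for $y<0$. For $R\ge1$ put $k^R(z)=k(Rz)$. Two such representatives differ by an entire element of $\mathcal K_+$, so this *scaling* is well defined and continuous on classes. If $(k,\sigma)\in\mathcal D$ has finite degree, then for this representative $\varphi$ is entire in $w$, and $(k^R,\sigma^R)$ again lies in $\mathcal D$.

**Proof of Theorem 3:** Here $r=0$. Let $Z$ be the centralizer of $m$ in $K_{\mathbb C}$. Put $\mathrm{Fl}=Z\mathcal K_+\backslash\mathcal K$ and $\bar{\mathcal D}=Z\mathcal K_+\backslash\mathcal D$. The polynomial points of the flag manifold $\mathrm{Fl}$ form an increasing union of projective varieties $\mathrm{Fl}_d$. We take each of them invariant under scaling and under right multiplication by $K_{\mathbb C}$.

Let $\mathcal X_d\subset\bar{\mathcal D}$ be the projective variety where $k\in\mathrm{Fl}_d$ and $\sigma=E$. We show that $\bigcup_d\mathcal X_d\to\bar{\mathcal D}$ is a weak equivalence. The theorem follows by pulling back the principal $Z$-bundle, and by (6).

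Take a family in $\bar{\mathcal D}$ parametrized by a disc, with boundary in some $\mathcal X_d$. By Lemma 6.1 we may assume that it has degree at most $\nu$. For $2n>\nu$, consider the deformation
$$(k,\sigma)\longmapsto\big(k^RR^{-nH},\ R^{-2n}\operatorname{Ad}(R^{nH})\sigma^R\big).\tag{7}$$
It replaces $\varphi$ by $R^{-2n}\varphi^R$, so it preserves $\bar{\mathcal D}$ and each $\mathcal X_d$. As $R\to\infty$ its second component tends to $E$, because the weights of $V$ are nonpositive. By Lemma 6.2 its first component is locally
$$(k_1^RR^{-nH})\,(R^{nH}k_2^RR^{-nH}).$$
The first factor stays in a fixed $\mathrm{Fl}_d$, and the second tends to $1$ if $j$ is large.

So, after enlarging $d$, the family enters every neighborhood of $\mathcal X_d$. Since $\mathcal X_d$ is a compact polyhedron in a manifold, some neighborhood deforms into it, keeping $\mathcal X_d$ fixed. ∎

**Proof of Corollary 1.1:** Let $c$ be the Coxeter number, and let $E_-\in V$ be a nonzero vector of the lowest weight $2-2c$. Given a family in $\bar{\mathcal D}$, choose $\nu$ large and $d>c(\nu+1)$ prime to $c$. Use Lemma 6.1 to arrange $\Pi_\nu\sigma=\varepsilon z^dE_-$ with $\varepsilon\ne0$. Under (7) with $2n=d/c$, the loop $\sigma$ tends to $\sigma_0=E+\varepsilon z^dE_-$. As above, the family deforms into
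$$\mathcal X(\sigma_0)=\{k\in K_{\mathbb C}[z]\backslash K_{\mathbb C}[z,z^{-1}]:\ k\sigma_0k^{-1}\in z\,\mathfrak p_{\mathbb C}[z]\}.$$

We use the following case of [GKM, §3]. Grade loops by the exponent of $z$ plus the weight of $nH$. Then $\mathcal X(\sigma_0)$ is paved by affine spaces provided that:

- $\sigma_0$ is homogeneous of degree at least $1$;
- no root of $K_{\mathbb C}$ takes an integer value on $nH$;
- no nonzero unstable vector of $\mathfrak p_{\mathbb C}^*$ vanishes on $[\mathfrak k_{\mathbb C},\sigma_0(1)]$.

The degree of $\sigma_0$ is $d/c$. The values of the roots are $jd/c$ with $0<|j|<c$. The element $\sigma_0(1)$ is regular semisimple [Ko], so its centralizer contains no nonzero nilpotent; this is the third condition.

Every homology class is carried by a family. Hence the odd homology of $\bar{\mathcal D}$ vanishes with all coefficients. Universal coefficients and (6) finish the proof. ∎

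## 7. Split quartics

From now on $G=SL_3(\mathbb R)$ and $f$ is regular. Then $K_{\mathbb C}=PSL_2(\mathbb C)$, and $\mathfrak p_{\mathbb C}$ is the space of quartics in a basis $X,Y$ of $\mathbb C^2$ with $HX=X$ and $HY=-Y$. We write $k\varphi$ for the action. The slice is
$$S'=\{X^3Y+\sigma_3XY^3+\sigma_4Y^4\}.$$
Call $[\ell]\in\mathbb P^1$ a *root* of a quartic if $\ell$ divides it. The map $(k,\sigma)\mapsto(k\sigma,[kY])$ identifies $K_{\mathbb C}\times S'$ with the quartics having a marked simple root. In particular, $\mathcal D\to r+\mathcal P_+$ is a local diffeomorphism.

Fix the lift $\tilde m\in SU_2$ and keep only the corresponding parts of $\mathcal D$ and $\mathcal K$. Thus $k$ takes values in $SL_2(\mathbb C)$, up to a global sign, and
$$\mathcal D\approx\mathcal L_{\tilde M},\qquad \mathcal K\approx SO_3\times\Omega\mathbb S^3,$$
where the first factor is evaluation at $x=0$. Let $\mathcal O_+$ and $\mathcal O_-$ be the algebras of $W^{1,2}$ functions on the circle which extend holomorphically to $|z|<1$ and to $1<|z|\le\infty$, respectively.

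A point of $\mathcal D$ is *split* if its marked root extends to a continuous map $u:\bar{\mathbb H}\to\mathbb P^1$ which is holomorphic in $\mathbb H$. Let $\mathcal Z$ be the set of split points, and let $\mathcal Y=\mathcal D\smallsetminus\mathcal Z$.

For a split point, $u$ is a root of $\varphi$ everywhere. Dividing $\varphi$ by its lowest power of $z$ shows that $u$ has a limit $u_\infty$ at $i\infty$. This limit is fixed by $m$ and is a root of $r$, where every point counts as a root of $0$. For $M\neq I$ there are finitely many possible limits.

After acting by a constant in $SU_2$, we may assume that $u_\infty=[Y]$. Then $\tilde m=\exp(\pi i\alpha_uH)$ with $\alpha_u=\pm\alpha$. For $0<\alpha<1$, the two fixed points of $m$ give the two signs. Let $\alpha',\alpha''\in(0,1]$ be congruent modulo $1$ to $\alpha_u$ and $2\alpha_u$.

We have $u=[Y+z^{\alpha'}\zeta X]$, with $\zeta$ meromorphic in the disc and finite at $0$. By Bézout's identity in $\mathcal O_+$, there is $g\in\mathcal K_+$ with $u=g[Y]$. Then
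$$g^{-1}\varphi=\rho X^3Y+(\text{multiples of }Y^2),\qquad kY=\rho^{-1/2}gY,$$
where $\rho$ has no zeros on $\mathbb R$. Let $2\pi\beta$ be the increase of $\arg\rho$ over a period. Our choice of lift gives $\beta\equiv\alpha_u\pmod2$.

**Lemma 7.1.** *The set $\mathcal Z$ is closed, and $\beta$ is lower semicontinuous on it. If a sequence in $\mathcal Z$ and its limit have the same $\beta$, then the maps $u$ converge uniformly.*

**Proof:** Give $\mathbb P^1$ total area $1$. Stokes' theorem applied to $\log|gY|^2$ over one period gives
$$\operatorname{Area}(u)=\frac\beta2+\frac1{2\pi}\int_0^1\frac{\operatorname{Im}\langle(\partial_xk)Y,kY\rangle}{|kY|^2}\,dx.$$
The integral is continuous on $\mathcal K$.

Let split points $(\varphi_j,k_j)$ converge to $(\varphi,k)$. The quartic $\varphi(w)$ is zero at only finitely many points per period. Away from these points, the roots $u_j$ locally omit an open set. So a subsequence converges there, up to the boundary, to a holomorphic root $u$ of $\varphi$. Dividing out the zeros of $\varphi$ shows that $u$ extends across them. Hence the limit is split.

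Around each zero, and around $z=0$, take a small disc and a unitary affine coordinate on $\mathbb P^1$ centered at the value of $u$. The area of $u_j$ on that disc equals the number of its poles plus a boundary integral, and this integral converges to the area of $u$. A pole at $z=0$ is counted with its order, which may be fractional but has a fixed positive lower bound.

Thus area can only be lost in the limit. If none is lost, there are eventually no poles, and the maximum principle gives uniform convergence. ∎

For $M\ne I$, the *strata* of $\mathcal Z$ are the sets where $(u_\infty,\beta)$ is constant. For $M=I$, they are the sets where $\beta$ is constant.

**Lemma 7.2.** *Let $M\ne I$, and let $u_\infty$ be a root of $r$ fixed by $m$. The nonempty strata with limit $u_\infty$ are the following submanifolds.*

*(a) For each $\beta>0$ with $\beta\equiv\alpha_u\pmod 2$, there is one stratum, of complex codimension $\lceil\beta-\frac12\rceil$. It is homotopy equivalent to a circle, which maps to the generator of $\pi_1(\mathcal K)=\mathbb Z/2$.*

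*(b) If $\alpha=0$ and $u_\infty$ is a simple root of $r$, there is also a contractible stratum of codimension $0$, with $\beta=0$.*

*For $M=I$ there is one stratum for each positive $\beta\equiv\alpha\pmod2$. It has complex codimension $\beta-1$, and the inclusion of any of its $SO_3$-orbits is a homotopy equivalence.*

**Proof:** Both $\mathcal K_+$ and its subgroup fixing $[Y]$ are contractible. The coefficients of $g^{-1}\varphi$ other than $\rho$ range over affine spaces. So a stratum has the homotopy type of its space of functions $\rho$.

The value $\rho(i\infty)$ is the coefficient of $X^3Y$ in $r$. It is nonzero exactly when $u_\infty$ is a simple root, which forces $m=1$. According as this value is zero or not,
$$\rho=z^{\alpha'}\prod(z-z_i)\cdot\rho_1\qquad\text{or}\qquad\rho=\rho(i\infty)\prod(1-z/z_i)\cdot e^{z\rho_2}.$$
Here $|z_i|<1$, $\rho_1$ is invertible in $\mathcal O_+$, and $\rho_2\in\mathcal O_+$. In the second case $z_i\ne0$. This gives the possible values of $\beta$, and contractibility for $\beta=0$.

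Symmetric powers of the disc are contractible. Positive symmetric powers of the punctured disc are equivalent to a circle through the product map. So for $\beta>0$, evaluating $\rho$ at $x=0$ is a homotopy equivalence to $\mathbb C^*$. The diagonal part of $g^{-1}k$ is $\rho^{H/2}$, which gives the claim about $\pi_1$.

To compute the codimension, take $g=1$. By Lemma 7.1, nearby points of the stratum have $u=[Y+\zeta X]$ with $\zeta\in z^{\alpha'}\mathcal O_+$ small. They are the solutions of $\varphi(1,-\zeta)=0$. This equation takes values in $z^{\alpha''}\mathcal O_+$ and is submersive in $\varphi$. Its derivative in $\zeta$ is multiplication by $-\rho$, which is injective. The stratum is therefore a submanifold with normal space
$$z^{\alpha''}\mathcal O_+\big/\rho\,z^{\alpha'}\mathcal O_+,$$
of dimension $\beta+\alpha'-\alpha''=\lceil\beta-\frac12\rceil$.

For $M=I$, $\zeta$ ranges over $\mathcal O_+$, which gives codimension $\beta-1$. The stratum fibers over $\mathbb P^1=SO_3/SO_2$ through $u_\infty$, and each fiber is equivalent to its $SO_2$-orbits. ∎

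The strata with $\beta\le j$ form a closed set, and it is a finite union of submanifolds. By transversality and Baire's theorem, a family can be perturbed off all strata whose real codimension exceeds its dimension.

## 8. Non-split quartics

**Proposition 8.1.** *The map $\mathcal Y\to\mathcal K$, $(\varphi,k)\mapsto k$, is a weak equivalence.*

We use the Birkhoff decomposition of $z^{-\Theta}k$, in its Iwahori form when $0<\alpha<1$ [PS, Ch. 8]. In our notation it says that each $k\in\mathcal K$ factors as
$$k=k_+\,c\,z^{\iota H}k_-,\qquad k_+\in\mathcal K_+,\quad c\in SL_2(\mathbb C),\quad k_-\in SL_2(\mathcal O_-),\tag{8}$$
for a unique $\iota=\iota(k)\ge0$, and that $\iota\equiv\pm\alpha/2\pmod1$. The function $\iota$ is upper semicontinuous. Its level sets are submanifolds whose codimension tends to infinity with $\iota$.

By (8), $\iota(k)$ is the largest number such that $z^{-\iota}kt$ extends boundedly and holomorphically to $\mathbb H$ for some nonzero $t\in\mathcal O_-^2$. It is attained by $t=k_-^{-1}X$.

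**Lemma 8.2.** *Let $n$ be a positive integer.*

*(a) A split point satisfies $\iota(kz^{-nH})\ge n-\beta/2$.*

*(b) A family in $\mathcal Y$ of degree at most $\nu$ satisfies $\iota(kz^{-nH})<n/2$ for all large $n\not\equiv\pm\alpha\pmod2$.*

**Proof:** For (a), factor $\rho=z^\beta\rho_+\rho_-$ with $\rho_\pm$ invertible in $\mathcal O_\pm$. For $t=\rho_-^{1/2}Y$ we get $kz^{-nH}t=z^{n-\beta/2}\rho_+^{-1/2}gY$, as required.

For (b), put $\hat k=kz^{-nH}$. Then
$$\varphi=z^{2n}\hat k\psi,\qquad \psi=Y\big(X^3+z^{-4n}\sigma_3XY^2+z^{-6n}\sigma_4Y^3\big).\tag{9}$$
Factor $\hat k$ as in (8), and suppose that $\iota=\iota(\hat k)>n/2$. The coefficient of $Y^4$ in $k_-\psi$ lies in $\mathcal O_-$. Since $\varphi$ is bounded, the product of this coefficient with $z^{2n-4\iota}$ extends boundedly to $\mathbb H$. So the coefficient vanishes. This means that $t=k_-^{-1}X=t_1X+t_2Y$ divides $\psi$ on $|z|\ge1$.

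If $t_1\equiv0$, then $[kY]=[\hat kt]=[k_+cX]$ extends to $\mathbb H$, so the point is split. Hence $t$ divides the cubic in (9). The elementary bound on the roots of a cubic gives $t_2=O(z^{\nu-2n})$ at $z=\infty$. Therefore $z^{n-\nu}z^{-nH}t$ lies in $\mathcal O_-^2$, and this vector shows that $\iota(k)\ge n-\nu$. That is impossible for large $n$, since $\iota$ is bounded on a family.

So $\iota(\hat k)\le n/2$, and the congruence condition excludes equality. ∎

**Proof of Proposition 8.1:** Take a map $k:\mathbb D^i\to\mathcal K$ together with a lift of its boundary to $\mathcal Y$. We must extend the lift after a homotopy of these data, and we may work modulo $\mathcal K_+$. Since $\mathcal Y$ is open, Lemma 6.1 lets us assume that the boundary family has finite degree.

Choose $n$ large, as in Lemma 8.2(b). Then $\hat k=kz^{-nH}$ has $\iota<n/2$ on the boundary. The set $\iota\ge n/2$ has large codimension, so after a perturbation relative to the boundary we have $\iota(\hat k)<n/2$ on the whole disc.

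Let $\mathcal P_-$ be the space of loops of quartics with only negative exponents. We claim that
$$\mathcal P_+\oplus\mathcal P_-\ni(\theta,\eta)\longmapsto\theta-z^{2n}\hat k\eta$$
maps onto the space of all twisted functions. By (8) we may take $\hat k=cz^{\iota H}$. On the weight $j\in[-4,4]$, the second summand supplies all admissible exponents below $2n+j\iota$. This number is positive, and the first summand supplies all positive exponents. This proves the claim.

The solutions $\psi\in E+\mathcal P_-$ of $z^{2n}\hat k\psi\in r+\mathcal P_+$ therefore form a bundle of affine spaces over $\mathbb D^i$. Extend to the disc the section given on the boundary by (9). For large $R$, $\psi^R$ is close to $E$ on all of $|z|\ge1$. So
$$\Big((Rz)^{2n}\hat k^R\psi^R,\ \ \hat k^R\,\varpi(\psi^R)\,(Rz)^{nH}\Big)\tag{10}$$
is a family of pairs $(\varphi,k)$ in $\mathcal D$.

On the boundary $\varpi(\psi^R)=1$, so there (10) is the given lift after scaling by $R$. Scaling preserves $\mathcal Y$, by analytic continuation of the marked root. Since $\varpi(\psi^R)$ is close to $1$, the second component of (10) is homotopic to $k^R$ relative to the boundary.

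Finally, scaling and right multiplication by $SL_2(\mathcal O_-)$ preserve $\iota$. By Lemma 8.2(a), the family (10) meets only strata with $\beta>n$. These have large codimension, so a last perturbation, fixed on the boundary, moves the family into $\mathcal Y$. ∎

## 9. Proof of Theorem 1 and final remarks

**Proof of Theorem 1:** Let $\mathcal D_j$ be the complement of the strata with $\beta\le j$. The connectivity of $\mathcal Y\subset\mathcal D_j$ tends to infinity with $j$. We recover $\mathcal D$ from $\mathcal D_j$ by restoring the strata in decreasing order of $\beta$.

When it is restored, each stratum is a closed submanifold, by Lemma 7.1. By Lemma 7.2 it is equivalent to a space $C$ which is a point, a circle or, for $M=I$, an orbit of $SO_3$. Its complex normal bundle is trivial over $C$; in the last case the action trivializes it. So restoring a stratum of complex codimension $d$ attaches $C\times\mathbb D^{2d}$.

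Each attaching map can be perturbed into $\mathcal Y$. There are two cases.

- Suppose that all values of $\beta$ are congruent modulo $2$. The strata with larger $\beta$ then have real codimension at least $2d+4$, which exceeds $\dim(C\times\mathbb S^{2d-1})$.
- Otherwise $0<\alpha<1$, and both fixed points of $m$ are roots of $r$. Then $r$ is a multiple of $X^2Y^2$, so $SO_2$ acts on $\mathcal D$ preserving the strata. We take $C$ to be an orbit, and the attaching map is the orbit of a sphere $\mathbb S^{2d-1}$. The strata with larger $\beta$ have real codimension at least $2d$. So we can perturb this sphere into $\mathcal Y$ and then take its orbit.

Letting $j\to\infty$, we see that $\mathcal D$ is weakly equivalent to $\mathcal Y$ with all these handles attached directly to it.

By Proposition 8.1 we may replace $\mathcal Y$ by $\mathcal K$. The projection to $\mathcal K$ is defined on all of $\mathcal D$, so each attaching map into $\mathcal K$ extends over $C\times\mathbb D^{2d}$. It therefore factors through $C$ up to homotopy, and the handle becomes $C\times\mathbb S^{2d}$, glued along $C\times\{\text{point}\}$. By Lemma 7.2, the gluing map of a circle is homotopic to the inclusion of $SO_2$ in the first factor of $SO_3\times\Omega\mathbb S^3$. For $M=I$ the gluing map is the inclusion of $SO_3$, and the codimensions $\beta-1$ give (1).

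It remains to list the limits $u_\infty$ for $M\ne I$. The quartic $r$ is the restriction of the quadratic form $v^Trv$ to the conic $v^Tv=0$. The symmetric matrix $r$ has the same Jordan type as $L=s+f_\infty$.

Suppose that $\alpha\in\{0,1\}$. By the classification of pencils of conics, the root multiplicities of $r$ are
$$(1,1,1,1),\quad(2,1,1),\quad(2,2),\quad(3,1),\quad(4),$$
in the order of the second table. So $r$ has $p$ roots, of which $p_1$ are simple. For $\alpha=1$, each root gives $\beta=1,3,\dots$, hence a copy of $W_2$. For $\alpha=0$, each root gives $\beta=2,4,\dots$, hence a copy of $W_4$, and each simple root also gives an isolated point.

Suppose that $0<\alpha<1$. The fixed points of $m$ are the isotropic lines $(1,\pm i,0)$ in its plane of rotation. There $r$ takes the values $r_{11}-r_{22}\pm2ir_{12}$, whose product is the discriminant of $r$ on that plane. So both points are roots if $L$ is scalar on the plane, as it must be for $\alpha\ne\frac12$. Exactly one is a root for a Jordan block, and neither is a root for two distinct eigenvalues.

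The two fixed points give $\beta=\alpha+2j$ and $\beta=2-\alpha+2j$, with $j\ge0$. The formula $d=\lceil\beta-\frac12\rceil$ turns these into $W_0$ and $W_4$ for $\alpha<\frac12$, into $W_0$ and $W_2$ for $\alpha=\frac12$, and into two copies of $W_2$ for $\alpha>\frac12$. Changing the lift adds $1$ to $\alpha_u$, which exchanges $W_0$ and $W_2$ in the case of a Jordan block. ∎

Theorems 2 and 3 hold in every dimension, but we have extracted a list of cells from them only for $\mathbb S^2$. For $n\ge3$ the marked root becomes an isotropic flag in which $\varphi$ is a Hessenberg matrix. The limits of such flags at the cusp can form varieties of positive dimension, and the general position argument above no longer applies. We do not determine the attaching maps in that case.

## References

[AGS] E. Alves, V. Goulart and N. C. Saldanha, *Homotopy type of spaces of locally convex curves in the sphere $\mathbb S^3$*, arXiv:2205.10928.

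[BGM] O. Biquard, O. García-Prada and I. Mundet i Riera, *Parabolic Higgs bundles and representations of the fundamental group of a punctured surface into a real group*, Adv. Math. 372 (2020).

[CM] D. Collingwood and W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[CN] T.-H. Chen and D. Nadler, *Real and symmetric quasi-maps*, arXiv:1805.06564.

[D] S. K. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[DS] V. Drinfeld and V. Sokolov, *Lie algebras and equations of Korteweg–de Vries type*, J. Soviet Math. 30 (1985).

[F] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.

[GKM] M. Goresky, R. Kottwitz and R. MacPherson, *Purity of equivalued affine Springer fibers*, Represent. Theory 10 (2006); section numbers as in arXiv:math/0305141.

[GS] V. Goulart and N. C. Saldanha, *A CW complex homotopy equivalent to spaces of locally convex curves*, arXiv:2112.14539.

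[GW] D. Gaiotto and E. Witten, *S-duality of boundary conditions in $\mathcal N=4$ super Yang–Mills theory*, arXiv:0807.3720.

[H] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[HM] S. He and R. Mazzeo, *The extended Bogomolny equations and generalized Nahm pole boundary condition*, arXiv:1710.10645.

[Ko] B. Kostant, *The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group*, Amer. J. Math. 81 (1959).

[Kr] P. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Differential Geom. 32 (1990).

[L] J. A. Little, *Nondegenerate homotopies of curves on the unit 2-sphere*, J. Differential Geom. 4 (1970).

[OK] V. Ovsienko and B. Khesin, *Symplectic leaves of the Gel'fand–Dikii brackets and homotopy classes of nondegenerate curves*, Funct. Anal. Appl. 24 (1990).

[PS] A. Pressley and G. Segal, *Loop Groups*, Oxford University Press, 1986.

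[S] N. C. Saldanha, *The homotopy type of spaces of locally convex curves in the sphere*, Geom. Topol. 19 (2015); arXiv:1207.4221.

[Si] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[SK] B. Shapiro and B. Khesin, *Homotopy classification of nondegenerate quasiperiodic curves on the 2-sphere*, Publ. Inst. Math. (Beograd) 66(80) (1999).

[V] M. Vergne, *Instantons et correspondance de Kostant–Sekiguchi*, C. R. Acad. Sci. Paris 320 (1995).
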